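\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conclremarks}[theorem]{Concluding Remarks}
\newenvironment{proof}{\noindent\textbf{Proof.} }{\hfill$\Box$\medskip}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Grothendieck's Inequality and Projective Modules for Hardy Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The purpose of this paper is to prove Grothendieck's inequality for noncommutative $H^\infty$ algebras and to determine the projective Hilbert modules over the disc algebra. Both problems are raised by the model theory of Muhly and Solel \cite{MS05}. That theory presents a representation of a Hardy algebra $H^\infty(E)$ as a quotient of an isometric representation, which is thought of as a projective module. Its principal example is the analytic crossed product $M\rtimes_\alpha\mathbb{Z}_+$. It begins with a dilation, and so it requires complete contractivity. A Hilbert module in the sense of Douglas and Paulsen \cite{DP89}, however, is only required to be bounded. One would like to know what replaces dilation for bounded maps, and whether the modules in the model really are projective.

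For a $C^*$-algebra the first question is answered by the noncommutative Grothendieck inequality of Pisier \cite{P78} and Haagerup \cite{H85}, which controls every bounded bilinear form by states. Bourgain \cite{B84a,B84b} proved the corresponding theorem for $H^\infty(\mathbb{T})$ and showed that $L^1/H^1_0$ has cotype $2$. Simpler proofs were given by Kislyakov \cite{Ki91} and Pisier \cite{P92a}. A good deal of Hardy space theory, including interpolation \cite{P92b}, has been extended to triangular matrices and to Arveson's subdiagonal algebras \cite{A67}. Whether Bourgain's theorem extends is a problem recorded by Pisier and Xu \cite[Section 8]{PX03}. As far as we know, it has not even been decided whether the noncommutative $L^1/H^1_0$ has finite cotype.

Our main result, Theorem \ref{main}, solves this problem. Let each of $\A$ and $\B$ be a maximal subdiagonal algebra of a $\sigma$-finite von Neumann algebra, a nest algebra on a separable space, or the Hardy algebra of an invertible correspondence over a $\sigma$-finite $W^*$-algebra. \emph{Then the dual of $\A$ has cotype $2$, and for every bounded bilinear form $V$ on $\A\times\B$ there are states such that}
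\begin{equation}\label{GT}
|V(x,y)|\le C\|V\|\,\bigl(\phi_1(x^*x)+\phi_2(xx^*)\bigr)^{1/2}\bigl(\psi_1(y^*y)+\psi_2(yy^*)\bigr)^{1/2}.
\end{equation}
The constant $C$ is absolute. We assume neither weak$^*$ continuity nor an approximation property. The theorem covers analytic crossed products by automorphisms, the algebra of bounded analytic $B(H)$-valued functions, and the upper triangular $n\times n$ matrices, uniformly in $n$.

The second question goes back to \cite{DP89}. Carlson and Clark \cite{CC95} showed that a contractive projective module over the disc algebra is similar to an isometric one. With Foia\c{s} and Williams \cite{CCFW}, they showed that unitary modules are projective, and that isometric modules are projective among the modules similar to contractive ones. Pisier's solution of the Halmos problem \cite{P97} implies that the shift of infinite multiplicity is not projective. This left undecided the shifts of finite multiplicity, including $H^2$ itself, and the modules that are not similar to contractive ones; see Clou\^atre \cite{C13a,C13b}. We prove in Theorem \ref{projective} that \emph{a Hilbert module over the disc algebra is projective if and only if it is given by an operator similar to an isometry with finite dimensional cokernel}. Thus the model of a contraction is a projective resolution exactly when both defect indices are finite.

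Both results depend on analytic cut-off functions. In the commutative theory one may use $g/(g+k)$, where $g$ and $k$ are analytic with positive real part. Such a quotient is estimated by the inequality $|g+k|\ge\re g+\re k$, whose square is false for operators. Our substitute is
\[
g^{\gamma}(g+k)^{-\gamma},
\]
where $g$ and $k$ are sectorial and $\gamma$ is small. Kato's theorem on fractional powers \cite{Ka61} compares $g^\gamma$ with $(\re g)^\gamma$, and small powers preserve the order of positive operators. The norm of this cut-off is close to $1$ when $\gamma$ is close to $0$, and that is what lets us dispense with approximation properties.

Section 2 contains the background and a reduction to algebras with a finite trace. The cut-offs are constructed in Section 3. In Section 4 we use them to truncate Rademacher sums and obtain cotype $2$, and in Section 5 we prove (\ref{GT}). Section 6 treats modules over the disc algebra.

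\section{Preliminaries}

The letter $C$ denotes an absolute constant that may change from line to line, and $C_p$ denotes one that depends only on $p$. We write $Y^{\#}$ for the dual of a Banach space $Y$, reserving the asterisk for adjoints. The $\varepsilon_i$ are independent symmetric signs. The space $Y$ has \emph{cotype $2$} if there is a constant $c$ such that
\[
\sum\|y_i\|^2\le c^2\,\EE\Bigl\|\sum\varepsilon_iy_i\Bigr\|^2
\]
for all finite sequences in $Y$. The least such $c$ is $c_2(Y)$.

We use the minimax theorem \cite{F53} in the following form. Let $\Psi(e,D)$ be convex and lower semicontinuous in $e$ on a compact convex set, and concave in $D$ on a convex set. If for each $D$ there is an $e$ with $\Psi(e,D)\le c$, then a single $e$ serves for all $D$.

\subsection{Subdiagonal Algebras}

\begin{definition}
A weak$^*$ closed unital subalgebra $\A$ of a von Neumann algebra $\M$ is \emph{subdiagonal} if $\A+\A^*$ is weak$^*$ dense in $\M$ and there is a faithful normal conditional expectation $\Phi$ of $\M$ onto $\A\cap\A^*$ that is multiplicative on $\A$. It is \emph{maximal} if no larger algebra is subdiagonal with respect to $\Phi$. It is \emph{finite} if $\tau\circ\Phi=\tau$ for a faithful normal tracial state $\tau$.
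\end{definition}

Suppose that $\A$ is finite. Then so is $\A^*$. Let $H^p$ be the closure of $\A$ in $L^p=L^p(\M,\tau)$, and let $H^p_0$ be the closure of $\A_0=\A\cap\ker\Phi$. By results of Arveson \cite{A67} and Exel \cite{E88}, $\A$ consists of all $x\in\M$ with $\tau(x\A_0)=0$. In particular $H^2\cap\M=\A$.

Since $L^2=H^2\oplus(H^2_0)^*$, a self-adjoint $w\in L^2$ has the form $\Phi(w)+v+v^*$ with $v\in H^2_0$. Its \emph{conjugate} $\tilde w=i(v^*-v)$ is self-adjoint and satisfies
\[
w+i\tilde w\in H^2,\qquad\|\tilde w\|_2\le\|w\|_2 .
\]
Products of unbounded elements are taken in the $*$-algebra of operators affiliated with $\M$.

\subsection{Hardy Algebras and Nest Algebras}

Let $E$ be a $W^*$-correspondence over $M$, with left action $\varphi$ and Fock space $\mathcal{F}(E)=M\oplus E\oplus E^{\otimes2}\oplus\cdots$. The Hardy algebra $H^\infty(E)$ is the weak$^*$ closed subalgebra of $\mathcal{L}(\mathcal{F}(E))$ generated by $M$ and the creation operators \cite{MS04}. We call $E$ \emph{invertible} if it is full and $\varphi$ is an isomorphism onto $\mathcal{L}(E)$. An automorphism $\alpha$ of $M$ gives the invertible correspondence ${}_\alpha M$, whose Hardy algebra is $M\rtimes_\alpha\mathbb{Z}_+$ \cite[Section 6]{MS05}.

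\begin{definition}
A closed subalgebra $\A$ of a von Neumann algebra is \emph{admissible} if there are a finite subdiagonal algebra $\B$, a complete contraction $J:\A\to\B$ and a contraction $P:\B\to\A$ such that $PJ$ is the identity.
\end{definition}

The maps $J$ and $P$ are linear. They need not be multiplicative or weak$^*$ continuous.

\begin{proposition}\label{admissible}
The following algebras are admissible.
\begin{enumerate}
\item[(i)] Nest algebras on separable Hilbert spaces.
\item[(ii)] Maximal subdiagonal algebras of $\sigma$-finite von Neumann algebras.
\item[(iii)] $H^\infty(E)$, when $E$ is invertible and $M$ is $\sigma$-finite.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\A$ be weak$^*$ closed. Suppose there are finite subdiagonal algebras $\B_n$, with traces $\tau_n$, and complete contractions $J_n:\A\to\B_n$ and $P_n:\B_n\to\A$ such that $P_nJ_nx\to x$ weak$^*$ for every $x$. The $\ell^\infty$-direct sum $\B$ of the $\B_n$ is finite subdiagonal for the trace $\sum2^{-n}\tau_n$. Put $Jx=(J_nx)$, and let $P((y_n))$ be the weak$^*$ limit of $P_ny_n$ along a fixed free ultrafilter. These maps show that $\A$ is admissible.

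In case (i), such sequences exist with each $\B_n$ a finite dimensional nest algebra. This is the semi-discreteness theorem of Paulsen, Power and Ward \cite{PPW}.

In case (ii), $\A$ is invariant under the modular group of a faithful normal state $\omega=\omega\circ\Phi$ \cite{JOS}. For subdiagonal algebras with this invariance, Xu's form of Haagerup's reduction theorem \cite{X05} provides the following: a von Neumann algebra $\mathcal{R}\supseteq\M$, a subalgebra $\hat\A\supseteq\A$ of $\mathcal{R}$, and normal conditional expectations $\Gamma:\mathcal{R}\to\M$ and $\Gamma_n:\mathcal{R}\to\mathcal{R}_n$, such that $\Gamma(\hat\A)=\A$, such that $\Gamma_n(\hat\A)=\hat\A\cap\mathcal{R}_n$ is a finite subdiagonal algebra of $\mathcal{R}_n$, and such that $\Gamma_nx\to x$ weak$^*$. Take for $J_n$ and $P_n$ the restrictions of $\Gamma_n$ and $\Gamma$.

In case (iii), let $\mathcal{N}$ be the algebra of block lower triangular operators in the $\sigma$-finite algebra $\mathcal{L}(\mathcal{F}(E))$. It is subdiagonal for the expectation onto the block diagonal. It has the invariance just used, because the projections onto the $E^{\otimes k}$ lie in the centralizer of $\omega$. So $\mathcal{N}$ is admissible, and it suffices to find a contractive projection of $\mathcal{N}$ onto $H^\infty(E)$.

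Since $E$ is invertible, $X\mapsto X\otimes I_E$ is an isomorphism of $\mathcal{L}(\mathcal{F}(E))$ onto $\mathcal{L}(\mathcal{F}(E)\otimes E)$. Define $\Lambda(X)$ by requiring that $\Lambda(X)\otimes I_E$ be the compression of $X$ to $\mathcal{F}(E)\otimes E=\mathcal{F}(E)\ominus M$. Then $\Lambda$ is a normal contraction that preserves $\mathcal{N}$ and fixes $H^\infty(E)$ pointwise. A fixed point $X\in\mathcal{N}$ has blocks $X_{j+k,j}=X_{k,0}\otimes I_{E^{\otimes j}}$. Its diagonals therefore lie in $H^\infty(E)$, and so does $X$, by Ces\`aro summation. Any point-weak$^*$ cluster point of $n^{-1}\sum_{j<n}\Lambda^j$ is the required projection.
\end{proof}

\subsection{Random Elements}

Let $\M$ have a faithful normal tracial state $\tau$. A \emph{density} is a positive invertible $D\in\M$ with $\tau(D)=1$. A \emph{random element} is a function on a finite probability space in which every point has positive mass. For a random element $y$ of $\M$, let $\|y\|_\infty$ be the largest of the norms of its values. For $2\le q<\infty$ put
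\[
[y]_q=\sup\bigl\{(\EE\|yh\|_q^q)^{1/q}:h\in\M,\ \|h\|_q\le1\bigr\}.
\]
Since $\|yh\|_q=\|y|h^*|\|_q$, it suffices by continuity to take $h=D^{1/q}$ with $D$ a density. Clearly $[xy]_q\le\|x\|_\infty[y]_q$. Moreover
\begin{equation}\label{norms}
\|\EE\,y^*y\|^{1/2}=[y]_2\le[y]_q\le\bigl\|\EE|y|^q\bigr\|^{1/q}.
\end{equation}
The first inequality is H\"older's. The second follows from the Araki--Lieb--Thirring inequality $\|yD^{1/q}\|_q^q\le\tau(|y|^qD)$; see \cite{Ko92}. We also write
\[
\|y\|_{rc}=\max\{[y]_2,[y^*]_2\}.
\]
For matrices, the next lemma is Epstein's concavity theorem \cite{Ep73}.

\begin{lemma}\label{concave}
For $v\in\M$ and $q\ge2$, the function $D\mapsto\|vD^{1/q}\|_q^q$ is concave on the set of densities.
\end{lemma}

\begin{proof}
Let $D=t_1D_1+t_2D_2$ with $t_j>0$ and $t_1+t_2=1$. The map
\[
x\mapsto\bigl(xD^{-z/2}(t_jD_j)^{z/2}\bigr)_{j=1,2}
\]
is a contraction from $\M$ to $\M\oplus_\infty\M$ when $\re z=0$, and from $L^2$ to $L^2\oplus_2L^2$ when $\re z=1$. By complex interpolation it is a contraction from $L^q$ to $L^q\oplus_qL^q$ when $z=2/q$. Apply it to $x=vD^{1/q}$.
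\end{proof}

\section{Analytic Cut-offs}

Throughout this section $\A\subseteq\M$ is a finite subdiagonal algebra.

\subsection{Sectorial Majorants}

\begin{definition}
An element $g\in\M$ is \emph{sectorial} if $\re g$ is positive and invertible and $-2\re g\le\im g\le2\re g$.
\end{definition}

Sums and adjoints of sectorial elements are sectorial. If $g$ is sectorial and $d=\re g$, then
\begin{equation}\label{form}
g=d^{1/2}(1+ib)d^{1/2},\qquad b=b^*,\quad\|b\|\le2 .
\end{equation}
Hence $g^{-1}=d^{-1/2}(1-ib)(1+b^2)^{-1}d^{-1/2}$ is sectorial, and
\begin{equation}\label{inverse}
\tfrac15d^{-1}\le\re(g^{-1})\le d^{-1}.
\end{equation}
Also $\|1-g/R\|<1$ for large $R$. So if $g\in\A$, the binomial series shows that the principal power $g^\beta$ lies in $\A$ for every real $\beta$.

The iteration in the next proof is familiar from the commutative theory; see \cite{Ki91}.

\begin{lemma}\label{majorant}
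For every positive invertible $w\in\M$ there is a sectorial $g\in\A$ with $\re g\ge w$ and $\|g\|_2\le30\|w\|_2$.
\end{lemma}

\begin{proof}
Put $w_0=w$, $w_{n+1}=|\tilde w_n|$ and $d=\sum_{n\ge0}2^{-n}w_n$. Then $d\ge w$, $\|d\|_2\le2\|w\|_2$ and
\[
\pm\tilde d\le\sum_{n\ge0}2^{-n}w_{n+1}\le2d.
\]
Thus $f=d+i\tilde d$ lies in $H^2$, satisfies $\|f\|_2\le3\|w\|_2$, and has the form (\ref{form}), with $d$ possibly unbounded. Its inverse $v=d^{-1/2}(1+ib)^{-1}d^{-1/2}$ lies in $\M$. It satisfies $0\le\re v\le w^{-1}$ and $\pm\im v\le2\re v$.

We claim that $v\in\A$. Let $\mathcal{K}$ be the closure of $d^{1/2}\A$ in $L^2$. The compression to $\mathcal{K}$ of left multiplication by $1+ib$ has real part $1$, and so is invertible. Hence there is $k\in\mathcal{K}$ with $(1+ib)k-d^{-1/2}\perp\mathcal{K}$. The element $x=d^{-1/2}k$ lies in $H^2$, and the orthogonality says that
\[
\tau(a^*(fx-1))=0,\qquad a\in\A .
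\]
Since $fx-1\in H^1$, we also have $\tau(a(fx-1))=0$ for $a\in\A_0$. As $\A^*+\A_0$ is weak$^*$ dense, $fx=1$. So $v=x\in H^2\cap\M=\A$.

Let $\eta=\|w\|^{-1}$. Then $v+\eta$ is sectorial, with real part at most $2w^{-1}$. Hence $g=10(v+\eta)^{-1}$ is a sectorial element of $\A$, and $\re g\ge w$ by (\ref{inverse}). Finally $g=10f\,v(v+\eta)^{-1}$, and $v(v+\eta)^{-1}$ is a contraction because $\re v\ge0$. Thus $\|g\|_2\le10\|f\|_2$.
\end{proof}

\subsection{Fractional Powers}

If $g$ and $g_1$ are sectorial and $0<|\beta|<1$, the usual integral formulas for powers give
\begin{equation}\label{integral}
g_1^\beta-g^\beta=\frac{\sin\pi\beta}{\pi}\int_0^\infty t^\beta(t+g_1)^{-1}(g_1-g)(t+g)^{-1}\,dt .
\end{equation}
Both resolvents have norm at most $1/t$. The next lemma is a form of Kato's theorem \cite{Ka61}. We include a proof because the behaviour of the constant as $\beta\to0$ matters.

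\begin{lemma}\label{kato}
If $g$ is sectorial, $d=\re g$ and $|\beta|\le1/4$, then $g^\beta d^{-\beta}$ and $d^{-\beta}g^\beta$ have norm at most $\exp(\pi|\beta|)$.
\end{lemma}

\begin{proof}
Assume $\beta\ne0$, and let $\xi$ and $\zeta$ be vectors. By the spectral theorem,
\[
\int_0^\infty t^{2\beta}\|d^{1/2}(t+d)^{-1}\xi\|^2dt=\frac{2\pi\beta}{\sin2\pi\beta}\|d^\beta\xi\|^2\le\frac\pi2\|d^\beta\xi\|^2 .
\]
Differentiating $\|\exp(-sg^*)\zeta\|^2$ shows that
\[
\int_0^\infty\|d^{1/2}\exp(-sg^*)\zeta\|^2ds=\tfrac12\|\zeta\|^2 .
\]
The Laplace transform has norm $\sqrt\pi$ on $L^2(0,\infty)$, so
\[
\int_0^\infty\|d^{1/2}(t+g^*)^{-1}\zeta\|^2dt\le\frac\pi2\|\zeta\|^2 .
\]
Since $g-d=id^{1/2}bd^{1/2}$ with $\|b\|\le2$, formula (\ref{integral}) and the Cauchy--Schwarz inequality give
\[
|\langle(g^\beta-d^\beta)\xi,\zeta\rangle|\le\pi|\beta|\,\|d^\beta\xi\|\,\|\zeta\| .
\]
Thus $\|g^\beta d^{-\beta}\|\le1+\pi|\beta|$. For the other product, replace $g$ by $g^*$ and take adjoints.
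\end{proof}

For positive operators, estimates of the following kind are due to Birman, Koplienko and Solomyak and to Ando; see \cite{An88}.

\begin{lemma}\label{holder}
If $g$ and $k$ are sectorial and $0<\beta\le1/4$, then
\[
\|(g+k)^\beta-g^\beta\|_{2/\beta}\le4\|k\|_2^\beta .
\]
\end{lemma}

\begin{proof}
Write $\Delta=(g+k)^\beta-g^\beta$. Fix $s>0$ and put $k_s=k1_{(s,\infty)}(|k|)$, so that $\|k-k_s\|\le s$. The integrand in (\ref{integral}) is $t^\beta$ times a difference of two resolvents. So the interval $(0,s)$ contributes an operator of norm at most $2s^\beta$. On $(s,\infty)$ we split $k$ into $k-k_s$ and $k_s$, and use $\beta\int_s^\infty t^{\beta-2}dt\le s^{\beta-1}/3$. This gives $\Delta=\Delta'+\Delta''$ with
\[
\|\Delta'\|\le3s^\beta,\qquad\|\Delta''\|_1\le\tfrac13s^{\beta-1}\|k_s\|_1 .
\]
Consequently
\[
\tau\bigl(1_{(4s^\beta,\infty)}(|\Delta|)\bigr)\le\tau\bigl(1_{(s^\beta,\infty)}(|\Delta''|)\bigr)\le\frac{\|k_s\|_1}{3s}.
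\]
Multiply by $2s$ and integrate over $s>0$ to obtain
\[
\tau\bigl((|\Delta|/4)^{2/\beta}\bigr)\le\frac23\int_0^\infty\|k_s\|_1\,ds=\frac23\|k\|_2^2 .
\]
\end{proof}

\subsection{Construction of the Cut-offs}

For $q\ge16$ put $\kappa_q=\exp(4\pi/q)$. Note that $\kappa_q<3$ and that $\kappa_q\to1$ as $q\to\infty$.

\begin{proposition}\label{weighted}
Let $q\ge16$ and let $D$ be a density. There is $h\in\A$ with $\|h\|_q\le C$ that has the following property. For every $y\in\M$ there is $e\in\A$ such that $\|e\|\le\kappa_q$, $\|ye\|\le\kappa_q$ and
\[
\|vD^{1/q}\|_q\le C\|yh\|_q\qquad\text{for }v=1-e,\ \ 1-e^*,\ \ y(1-e).
\]
\end{proposition}

\begin{proof}
Put $\gamma=2/q\le1/8$ and $\kappa=\kappa_q=\exp(2\pi\gamma)$. We use the L\"owner--Heinz inequality in the form $\|a^\beta a_1^{-\beta}\|\le1$, valid for $0\le a\le a_1$ with $a_1$ invertible and $0<\beta\le1/2$.

By Lemma \ref{majorant} choose a sectorial $g\in\A$ with $d:=\re g\ge D^{1/2}$ and $\|g\|_2\le30$. Set $h=g^\gamma$. Lemma \ref{kato} gives $\|h\|_q\le\kappa^{1/2}\|d\|_2^\gamma\le C$. Since $D^{1/q}=(D^{1/2})^\gamma$, it also gives
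\begin{equation}\label{hD}
\|h^{-1}D^{1/q}\|\le\kappa^{1/2},\qquad\|D^{1/q}h^{-1}\|\le\kappa^{1/2}.
\end{equation}

If $y=0$, take $e=1$. Otherwise apply Lemma \ref{majorant} to $|yh|^{1/\gamma}+\|yh\|_q^{1/\gamma}1$. We obtain a sectorial $k\in\A$ with
\[
\re k\ge|yh|^{1/\gamma},\qquad\|k\|_2^\gamma\le C\|yh\|_q .
\]
Define
\[
d_1=\re(g+k),\qquad h_1=(g+k)^\gamma,\qquad e=hh_1^{-1}\in\A .
\]
Both $d$ and $|yh|^{1/\gamma}$ are at most $d_1$. Therefore
\begin{align*}
\|e\|&\le\|hd^{-\gamma}\|\,\|d^\gamma d_1^{-\gamma}\|\,\|d_1^\gamma h_1^{-1}\|\le\kappa,\\
\|ye\|&\le\|yhd_1^{-\gamma}\|\,\|d_1^\gamma h_1^{-1}\|\le\kappa .
\end{align*}

Next, $(1-e)h=e(h_1-h)$, and hence $y(1-e)h=ye(h_1-h)$. By Lemma \ref{holder}, $\|h_1-h\|_q\le C\|yh\|_q$. Together with (\ref{hD}), this proves the estimates for $1-e$ and $y(1-e)$.

For $1-e^*$, put $z=h_1^2-h^2$ and observe that
\[
h(1-e)=(h-h_1)+zh_1^{-1}.
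\]
Lemmas \ref{kato} and \ref{holder}, with $\beta=2\gamma$, give $\|zd_1^{-2\gamma}\|\le2\kappa$ and $\|z\|_{q/2}\le4\|k\|_2^{2\gamma}$. Thus
\[
\|zh_1^{-1}\|_q^2\le\kappa\|zd_1^{-\gamma}\|_q^2=\kappa\|zd_1^{-2\gamma}z^*\|_{q/2}\le8\kappa^2\|k\|_2^{2\gamma}.
\]
So $\|h(1-e)\|_q\le C\|yh\|_q$. By (\ref{hD}), $\|D^{1/q}(1-e)\|_q\le C\|yh\|_q$, and we take adjoints.
\end{proof}

The minimax theorem removes the dependence on the density.

\begin{theorem}\label{cutoff}
There is an absolute constant $c_0\ge1$ with the following property. For every $q\ge16$ and every random element $y$ of $\M$, there is a random element $e$ of $\A$, on the same probability space, such that $\|e\|_\infty\le\kappa_q$, $\|ye\|_\infty\le\kappa_q$ and
\[
\max\bigl\{[1-e]_q,\ [1-e^*]_q,\ [y(1-e)]_q\bigr\}\le c_0[y]_q .
\]
\end{theorem}

\begin{proof}
The random elements $e$ of $\A$ that satisfy the first two inequalities form a weak$^*$ compact convex set. For such an $e$ and a density $D$, let $\Psi(e,D)$ be the sum of $\EE\|vD^{1/q}\|_q^q$ over $v=1-e$, $1-e^*$ and $y(1-e)$. This function is convex and weak$^*$ lower semicontinuous in $e$. By Lemma \ref{concave} it is concave in $D$.

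Given $D$, apply Proposition \ref{weighted} to each value of $y$. The element $h$ is the same for all of them, so we obtain an $e$ with
\[
\Psi(e,D)\le3C^q\,\EE\|yh\|_q^q\le(c_0[y]_q)^q .
\]
By the minimax theorem, one $e$ satisfies the resulting bound for all $D$.
\end{proof}

\section{Rademacher Sums and Cotype}

Call a finite sequence $(x_i)$ of operators \emph{normalized} if
\[
\Bigl\|\sum x_i^*x_i\Bigr\|\le1\quad\text{and}\quad\Bigl\|\sum x_ix_i^*\Bigr\|\le1 .
\]
The following moment bound is known. The tensor device in its proof comes from \cite{P00}.

\begin{lemma}\label{moments}
If $(x_i)_{i=1}^n$ is normalized and $F=\sum\varepsilon_ix_i$, then $\|\EE|F|^{2m}\|\le C_m$ for every positive integer $m$.
\end{lemma}

\begin{proof}
By the moment-cumulant formula, $\EE|F|^{2m}$ is a linear combination, with universal coefficients, of the sums
\[
S_\rho=\sum x_{i_1}^*x_{i_2}\cdots x_{i_{2m-1}}^*x_{i_{2m}} .
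\]
Here $\rho$ is a partition of $\{1,\dots,2m\}$ without singletons, and the indices are required to be constant on its blocks.

Attach a tensor factor $M_{n+1}(\mathbb{C})$ to each block. To a position $j$ associate $\sum_ix_i\otimes e_{0i}$, $\sum_ix_i\otimes e_{ii}$ or $\sum_ix_i\otimes e_{i0}$, according as $j$ is the first, an intermediate or the last element of its block. The matrix units are placed in the factor of that block, and $x_i$ is replaced by $x_i^*$ when $j$ is odd. These $2m$ operators are contractions, and their product is $S_\rho\otimes e_{00}\otimes\cdots\otimes e_{00}$. So $\|S_\rho\|\le1$.
\end{proof}

\begin{proposition}\label{truncation}
Let $\A$ be a finite subdiagonal algebra, let $(x_i)$ be a normalized sequence in $\A$, and let $F=\sum\varepsilon_ix_i$. For every $\lambda>0$ and every positive integer $p$ there is a random element $G$ of $\A$ with
\[
\|G\|_\infty\le30\lambda,\qquad\|F-G\|_{rc}\le C_p\lambda^{-p}.
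\]
\end{proposition}

\begin{proof}
Put $y=\lambda^{-1}F1_{(\lambda,\infty)}(|F|)$, so that $\|F-\lambda y\|_\infty\le\lambda$. Since $|y|^{16}\le(|F|/\lambda)^{16(p+1)}$, Lemma \ref{moments} and (\ref{norms}) give $[y]_{16}\le C_p\lambda^{-p-1}$. Take $e$ from Theorem \ref{cutoff} with $q=16$. Writing $F=(F-\lambda y)+\lambda y$, we find that
\[
\|e\|_\infty\le3,\qquad\|Fe\|_\infty\le6\lambda,\qquad[F(1-e)]_2\le2c_0\lambda[y]_{16}\le C_p\lambda^{-p}.
\]
The same argument, applied to $\A^*$ and $F^*$, gives a random element $f$ of $\A$ with
\[
\|f\|_\infty\le3,\qquad\|fF\|_\infty\le6\lambda,\qquad[F^*(1-f^*)]_2\le C_p\lambda^{-p}.
\]
Set $G=Fe+fF-fFe$. Then $\|G\|_\infty\le30\lambda$ and $F-G=(1-f)F(1-e)$. Hence $[F-G]_2\le4[F(1-e)]_2$ and $[(F-G)^*]_2\le4[F^*(1-f^*)]_2$.
\end{proof}

For a von Neumann algebra, the next theorem is the dual form of the Khintchine inequality of Lust-Piquard and Pisier \cite{LP91}. We pass to it from truncation by the iteration used by Haagerup and Musat \cite{HM07}.

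\begin{theorem}\label{cotype}
Let $\A$ be admissible. For every normalized sequence $(x_i)_{i=1}^n$ in $\A$ there is a function $G:\{-1,1\}^n\to\A$ with $\|G\|_\infty\le C$ and $\EE(\varepsilon_iG)=x_i$ for all $i$. Consequently $\A^{\#}$ has cotype $2$, and $c_2(\A^{\#})\le C$.
\end{theorem}

\begin{proof}
The map $J$ preserves normalized sequences and $P$ is contractive. So for the first assertion we may assume that $\A$ is finite subdiagonal. Proposition \ref{truncation} gives $G_0$ with $\|G_0\|_\infty\le C$ and $\|F-G_0\|_{rc}\le1/2$. By Bessel's inequality, the sequence $x_i'=2\EE(\varepsilon_i(F-G_0))$ is normalized. Repeat the construction with $(x_i')$ to obtain $G_1$, and continue. Then $G=\sum2^{-j}G_j$ has the required properties.

If $\omega_i\in\A^{\#}$, it follows that
\[
\Bigl|\sum\omega_i(x_i)\Bigr|=\Bigl|\EE\Bigl(\sum\varepsilon_i\omega_i\Bigr)(G)\Bigr|\le C\,\EE\Bigl\|\sum\varepsilon_i\omega_i\Bigr\| .
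\]
Every sequence with $\sum\|x_i\|^2\le1$ is normalized. The supremum of the left side over these sequences is $(\sum\|\omega_i\|^2)^{1/2}$.
\end{proof}

In particular the predual $L^1/H^1_0$ of a finite subdiagonal algebra has cotype $2$.

\section{Grothendieck's Inequality}

We first show that an operator into a space of cotype $2$ is small, on average, on bounded random elements with small $rc$-norm. The idea of enlarging a nearly extremal family comes from Pisier's treatment of $C^*$-algebras in \cite{P86}. It requires cut-offs of norm close to $1$.

\begin{proposition}\label{power}
There is an absolute constant $\theta\in(0,1)$ with the following property. Let $\A$ be a finite subdiagonal algebra, let $Y$ have cotype $2$, and let $u:\A\to Y$ be bounded and linear. Then every random element $x$ of $\A$ satisfies
\[
(\EE\|u(x)\|^2)^{1/2}\le2c_2(Y)\|u\|\,\|x\|_\infty^{1-\theta}\|x\|_{rc}^\theta .
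\]
\end{proposition}

\begin{proof}
Put $\eta=1/100$ and $\delta=\eta^2/c_0$. Fix $q=2000$, so that $\kappa:=\kappa_q\le1+\eta$.

A \emph{family} is a finite sequence $X=(x_i)$ of random elements of $\A$ on a common probability space. We say that $X$ is \emph{dominated} by a pair $(a,b)$ of random elements of $\M$ if, at every sample point,
\[
\sum_i|\langle x_i\xi,\zeta\rangle|\le\|a\xi\|\,\|b\zeta\|,\qquad\xi,\zeta\in L^2 .
\]
For $0<s\le1$, let $\X(s)$ consist of all families dominated by a pair with $\|a\|_\infty,\|b\|_\infty\le1$ and $[a]_q,[b]_q\le s$. Define
\[
N(X)=\Bigl(\EE\sum_i\|u(x_i)\|^2\Bigr)^{1/2},\qquad\Pi(s)=\sup_{X\in\X(s)}N(X).
\]
For $X\in\X(s)$, every sum $\sum\pm x_i$ has norm at most $1$. Hence $\Pi(s)\le c_2(Y)\|u\|$. We claim that
\begin{equation}\label{halving}
\Pi(\delta s)\le\tfrac12\Pi(s).
\end{equation}

Let $X\in\X(s)$ and $X'\in\X(\delta s)$, with dominating pairs $(a,b)$ and $(a',b')$. Apply Theorem \ref{cutoff} to $\A^*$ and $a'/\eta$, and then to $\A$ and $b'/\eta$. We obtain random elements $e$ and $f$ of $\A$, on the probability space of $X'$, such that
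\begin{gather*}
\|e\|_\infty,\ \|f\|_\infty\le\kappa,\qquad\|a'e^*\|_\infty,\ \|b'f\|_\infty\le\kappa\eta,\\
[1-e]_q,\ [1-f^*]_q\le\eta s .
\end{gather*}
On the product of the two probability spaces, let $Z$ be the concatenation of $fXe=(fx_ie)$ and $X'$. By the Cauchy--Schwarz inequality, $Z$ is dominated by
\[
a''=(|ae|^2+|a'|^2)^{1/2},\qquad b''=(|bf^*|^2+|b'|^2)^{1/2}.
\]
At every sample point,
\[
\|a''\|^2=\left\|\begin{pmatrix}aee^*a^*&ae(a')^*\\ a'e^*a^*&a'(a')^*\end{pmatrix}\right\|\le\kappa^2+\kappa\eta\le(1+2\eta)^2 .
\]
The triangle inequality in $L^{q/2}$ gives $\|a''h\|_q^2\le\|aeh\|_q^2+\|a'h\|_q^2$ for $h\in\M$. Hence
\[
[a'']_q\le[ae]_q+[a']_q\le[a]_q+[1-e]_q+\delta s\le(1+2\eta)s .
\]
The same bounds hold for $b''$. So $(1+2\eta)^{-2}Z\in\X(s)$, and
\begin{equation}\label{upper}
N(fXe)^2+N(X')^2=N(Z)^2\le(1+2\eta)^4\Pi(s)^2 .
\end{equation}

We next bound $N(fXe)$ from below. Let $\EE'$ denote averaging over the probability space of $X'$, and write
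\[
X-fXe=(1-f)X+X(1-e)-(1-f)X(1-e).
\]
By (\ref{norms}), $\EE'\|(1-e)\xi\|^2\le(\eta s)^2\|\xi\|^2$, and likewise for $1-f^*$. The $\EE'$-averages of the three families on the right are therefore dominated by $(a,\eta s1)$, $(\eta s1,b)$ and $(\eta s1,\eta s1)$, respectively. Since $[s1]_q=s$, each of these averages lies in $\eta\X(s)$. By convexity,
\[
N(fXe)\ge N(\EE'(fXe))\ge N(X)-3\eta\Pi(s).
\]
Insert this in (\ref{upper}) and let $N(X)$ approach $\Pi(s)$. We get
\[
N(X')^2\le\bigl((1+2\eta)^4-(1-3\eta)^2\bigr)\Pi(s)^2\le\tfrac14\Pi(s)^2,
\]
which proves (\ref{halving}).

Define $\beta$ by $\delta^\beta=1/2$. Since $\Pi$ is nondecreasing, (\ref{halving}) gives
\[
\Pi(s)\le2c_2(Y)\|u\|s^\beta .
\]
A single random element $x$ is dominated by $(|x|^{1/2},|x^*|^{1/2})$. If $\|x\|_\infty=1$, then (\ref{norms}) shows that it belongs to $\X(s)$ with $s=\|x\|_{rc}^{2/q}$. The proposition follows by homogeneity, with $\theta=2\beta/q$.
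\end{proof}

\begin{theorem}\label{main}
Let $\A\subseteq\M$ and $\B\subseteq\mathcal{N}$ be admissible algebras, for example any of those in Proposition \ref{admissible}.
\begin{enumerate}
\item[(i)] $\A^{\#}$ has cotype $2$, with an absolute constant.
\item[(ii)] If $Y$ has cotype $2$ and $u:\A\to Y$ is bounded and linear, then there are states $\phi_1,\phi_2$ on $\M$ such that
\[
\|u(x)\|\le Cc_2(Y)^2\|u\|\bigl(\phi_1(x^*x)+\phi_2(xx^*)\bigr)^{1/2},\qquad x\in\A .
\]
In particular, $u$ factors through a Hilbert space and extends boundedly to $\M$.
\item[(iii)] Every bounded bilinear form $V$ on $\A\times\B$ satisfies (\ref{GT}) for some states $\phi_1,\phi_2$ on $\M$ and $\psi_1,\psi_2$ on $\mathcal{N}$. In particular, $V$ extends to $\M\times\mathcal{N}$ with norm at most $C\|V\|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is contained in Theorem \ref{cotype}. For (ii), we first show that
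\begin{equation}\label{summing}
\Bigl(\sum\|u(x_i)\|^2\Bigr)^{1/2}\le K:=Cc_2(Y)^2\|u\|
\end{equation}
for every normalized sequence in $\A$. Replacing $u$ by $uP$ and $x_i$ by $Jx_i$, we may assume that $\A$ is finite subdiagonal.

Let $p$ be the least integer with $p\theta\ge1$, and let $F=\sum\varepsilon_ix_i$. For $j\ge0$ let $G_j$ be given by Proposition \ref{truncation} with $\lambda=2^j$. The probability space is finite, so $G_j\to F$ in norm at every point. Moreover
\[
\|G_{j+1}-G_j\|_\infty\le C2^j,\qquad\|G_{j+1}-G_j\|_{rc}\le C2^{-jp}.
\]
Proposition \ref{power} now gives
\[
(\EE\|u(G_{j+1}-G_j)\|^2)^{1/2}\le Cc_2(Y)\|u\|2^{-j\theta}.
\]
Summing over $j$ and using $\|G_0\|_\infty\le30$, we obtain $(\EE\|u(F)\|^2)^{1/2}\le Cc_2(Y)\|u\|$. The definition of cotype yields (\ref{summing}).

Now consider, on the compact convex set of pairs of states of $\M$, the functions
\[
(\phi_1,\phi_2)\mapsto\sum_i\Bigl(\|u(x_i)\|^2-K^2\phi_1(x_i^*x_i)-K^2\phi_2(x_ix_i^*)\Bigr),
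\]
where $(x_i)$ is any finite sequence in $\A$. They are continuous and affine, and they form a convex cone. By (\ref{summing}) each takes a nonpositive value. The minimax theorem gives a pair at which all are nonpositive, which is the inequality in (ii).

Let $\mathcal{H}$ be the Hilbert space obtained from $\M$ with the seminorm $(\phi_1(x^*x)+\phi_2(xx^*))^{1/2}$. Let $\iota:\M\to\mathcal{H}$ be the canonical map, and let $\mathcal{H}_0$ be the closure of $\iota(\A)$. Then $u=v\iota$ on $\A$, where $v:\mathcal{H}_0\to Y$ has norm at most $K$. Inserting the orthogonal projection onto $\mathcal{H}_0$ extends $u$ to $\M$.

For (iii), take $Y=\B^{\#}$ and $u(x)=V(x,\cdot)$. By (i) and (ii), $V(x,y)=(v\iota(x))(y)$ with $\|v\|\le C\|V\|$. The map that sends $y\in\B$ to the functional $\xi\mapsto(v\xi)(y)$ takes values in the Hilbert space $\mathcal{H}_0^{\#}$ and has norm at most $\|v\|$. Applying (ii) to this map gives (\ref{GT}). The extension is again obtained from orthogonal projections.
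\end{proof}

\begin{remark}\label{normclosed}\rm
Parts (ii) and (iii) also hold for the norm closed tensor algebra $\mathcal{T}_+({}_\alpha M)$, where $\alpha$ is an automorphism of a $\sigma$-finite $M$. The Ces\`aro means map $H^\infty({}_\alpha M)$ contractively into this algebra and converge to the identity on it, pointwise in norm. Limits along an ultrafilter therefore extend $V$ to the Hardy algebras, and extend $u$ to a map into $Y^{\#\#}$, which has the same cotype constant as $Y$.

In particular, let $\pi$ be any bounded Hilbert space representation of $\mathcal{T}_+({}_\alpha M)$ or of an admissible algebra. For each vector $\xi$ there are states such that
\begin{equation}\label{module}
\|\pi(x)\xi\|^2\le C\|\pi\|^2\|\xi\|^2\bigl(\phi_1(x^*x)+\phi_2(xx^*)\bigr).
\end{equation}
\end{remark}

\section{An Example: Modules over the Disc Algebra}

We now take $M=E=\mathbb{C}$, so that the tensor algebra is the disc algebra. A \emph{Hilbert module} is a Hilbert space with a polynomially bounded operator $T$, and a \emph{module map} is a bounded intertwiner. A module $P$ is \emph{projective} if every module map $P\to L$ lifts through every surjective module map $K\to L$. By forming pullbacks, one sees that it is equivalent to require that every surjective module map onto $P$ have a right inverse that is a module map.

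Let $m$ be normalized Lebesgue measure on $\mathbb{T}$, and let $P^2(\mu)$ be the closure of the polynomials in $L^2(\mu)$. If $\mu=w\,m+\mu_s$ is the Lebesgue decomposition, then
\begin{equation}\label{szego}
P^2(\mu)=P^2(w\,m)\oplus L^2(\mu_s);
\end{equation}
see \cite[Chapter V]{G69}. Also $H^\infty\subseteq P^2(w\,m)$, by bounded convergence of Fej\'er means.

From the earlier sections we need only the commutative case of (\ref{module}), which is Bourgain's theorem \cite{B84a}. It takes the following form.

\begin{lemma}\label{cover}
Let $T$ be polynomially bounded on $K$. There is a constant $c_T$ such that for each $\xi\in K$ there is a positive measure $\mu$ on $\mathbb{T}$, of mass at most $c_T^2\|\xi\|^2$, for which $p\mapsto p(T)\xi$ extends to a contractive module map $P^2(\mu)\to K$.
\end{lemma}

\begin{proposition}\label{hardy}
The Hardy module $H^2$ is projective.
\end{proposition}

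\begin{proof}
Let $Q:K\to H^2$ be a surjective module map, and let $T$ be the operator on $K$. Choose $c$ so that each $g\in H^2$ has a preimage of norm at most $c\|g\|_2$. Put $R=2(c^2c_T^2+1)^{1/2}$.

Let $\mathcal{C}$ be the set of module maps $X:H^2\to K$ with $\|X\|\le4R$. It is convex, and compact in the weak operator topology. For $X\in\mathcal{C}$, the operator $QX$ commutes with the shift, so it is multiplication by $f_X=QX1\in H^\infty$. We claim that for every density $D\in L^\infty(\mathbb{T})$ there is $X\in\mathcal{C}$ with
\begin{equation}\label{near}
\int|1-f_X|^2D\,dm\le\tfrac14 .
\end{equation}

Choose $g\in H^2$ with $\re g=D^{1/2}$ and $\|g\|_2\le2$. Choose $\xi\in K$ with $Q\xi=g$ and $\|\xi\|\le2c$. Take the measure that Lemma \ref{cover} assigns to $\xi$, and add $|g|^2m$ to it. We obtain a measure $\mu=w\,m+\mu_s$ of mass at most $R^2$, with $w\ge|g|^2$, and a contractive module map $W:P^2(\mu)\to K$ with $W1=\xi$. In terms of (\ref{szego}),
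\[
QW(v\oplus v')=vg .
\]
Indeed, this holds for polynomials, and both sides are continuous because $w\ge|g|^2$.

Choose $k\in H^2$ with $\re k=w^{1/2}$ and $\|k\|_2\le2R$. Put $\eta=1/(4R)$ and $\psi=(g+\eta k)^{-1}$. The real part of $g+\eta k$ is bounded away from zero on the disc, so $\psi\in H^\infty$. Almost everywhere on the circle,
\[
|\psi|\,(D^{1/2}+\eta w^{1/2})\le1 .
\]
For polynomials $p$ define $Xp=W(p\psi\oplus0)$. Then
\[
\|Xp\|^2\le\int|p|^2|\psi|^2w\,dm\le\eta^{-2}\|p\|_2^2,
\]
so $X$ extends to an element of $\mathcal{C}$. We have $f_X=g\psi$, and therefore
\[
|1-f_X|D^{1/2}=\eta|k||\psi|D^{1/2}\le\eta|k| .
\]
Since $\eta\|k\|_2\le1/2$, this proves (\ref{near}).

The left side of (\ref{near}) is convex and lower semicontinuous in $X$, and affine in $D$. By the minimax theorem one $X$ serves for all $D$. Then $\|1-f_X\|_\infty\le1/2$, so $QX$ is invertible. The module map $X(QX)^{-1}$ is a right inverse of $Q$.
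\end{proof}

\begin{theorem}\label{projective}
The Hilbert module given by a polynomially bounded operator $T$ on $P$ is projective if and only if $T$ is similar to the direct sum of a unitary operator and a unilateral shift of finite multiplicity. Either summand may be absent.
\end{theorem}

\begin{proof}
Unitary modules are projective \cite{CCFW}, and finite direct sums of projective modules are projective. So the condition is sufficient, by Proposition \ref{hardy}.

Suppose that $P$ is projective. We first show that the powers of $T$ are uniformly bounded below. If they are not, there are unit vectors $\xi_j$ and integers $n_j$ with $\|T^{n_j}\xi_j\|\le4^{-j}$. Apply Lemma \ref{cover} to $T^*$, and write $c=c_{T^*}$. We obtain measures $\mu_j$ of mass at most $c^2$ and contractions $W_j:P^2(\mu_j)\to P$ with
\[
W_j1=\xi_j,\qquad W_jS_j=T^*W_j,
\]
where $S_j$ is multiplication by $z$ on $P^2(\mu_j)$.

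Give $P^2(\mu_j)$ the module structure of $S_j^*$, and give $L^2(\mu_j)$ that of multiplication by $\bar z$. Then $W_j^*$ is a module map, and so is the orthogonal projection of $L^2(\mu_j)$ onto $P^2(\mu_j)$. By projectivity, the module map $(2^{-j}W_j^*)_j:P\to\bigoplus P^2(\mu_j)$ lifts to a module map $Z=(Z_j)_j:P\to\bigoplus L^2(\mu_j)$. Multiplication by $\bar z$ is unitary, so
\[
2^{-j}=\langle Z_j\xi_j,1\rangle\le c\|Z_j\xi_j\|=c\|Z_jT^{n_j}\xi_j\|\le c\|Z\|4^{-j}.
\]
This fails for large $j$.

Thus the powers of $T$ are uniformly bounded above and below. A Banach limit of $\langle T^n\xi,T^n\zeta\rangle$ defines an equivalent inner product in which $T$ is an isometry. Suppose that its cokernel is infinite dimensional. By the Wold decomposition, the shift $S$ of countably infinite multiplicity is a direct summand, and so is projective. Every polynomially bounded operator of the form
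\[
\begin{pmatrix}S^*&X\\0&S\end{pmatrix}
\]
is then similar to $S^*\oplus S$. But Pisier \cite{P97} constructed a polynomially bounded operator of this form that is not similar to a contraction. So the cokernel is finite dimensional.
\end{proof}

We return to models. Let $T$ be a contraction on $H$, and let $\mathcal{D}$ and $\mathcal{D}_*$ be the closures of the ranges of $I-T^*T$ and $I-TT^*$. Its minimal isometric dilation acts on $K=H\oplus H^2(\mathcal{D})$ and has cokernel isomorphic to $\mathcal{D}_*$ \cite[Section 3]{MS05}. So there is an exact sequence of Hilbert modules
\begin{equation}\label{resolution}
0\longrightarrow H^2(\mathcal{D})\longrightarrow K\longrightarrow H\longrightarrow0 .
\end{equation}
When $T$ is completely non-coisometric, this is the sequence that the canonical model expresses through the characteristic function.

\begin{corollary}
Let $T$ be a contraction, with the notation above.
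\begin{enumerate}
\item[(i)] The sequence (\ref{resolution}) is a projective resolution if and only if $\mathcal{D}$ and $\mathcal{D}_*$ are finite dimensional.
\item[(ii)] If $\mathcal{D}_*$ is finite dimensional and $A$ is any contraction, then every polynomially bounded operator $\left(\begin{smallmatrix}A&X\\0&T\end{smallmatrix}\right)$ is similar to a contraction.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) is immediate from Theorem \ref{projective}. In (ii), let $L$ be the module defined by the matrix, and let $L_0$ be the submodule on which $A$ acts. Since $K$ is projective, the map $K\to H=L/L_0$ lifts to $L$. The lift and the inclusion of $L_0$ give a surjective module map $L_0\oplus K\to L$. So $L$ is isomorphic to a quotient of a contractive module.
\end{proof}

When $T$ is the shift of multiplicity one, $A=T^*$ and $X$ is a Hankel operator, part (ii) is a theorem of Aleksandrov and Peller \cite{AP96}.

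\begin{conclremarks}\rm\hfill
\begin{enumerate}
\item[(i)] We have not proved (\ref{GT}) for the Hardy algebra of every correspondence. Lemma \ref{majorant} uses the fact that the real parts of analytic elements are dense in the self-adjoint part of an algebra. This fails for $E=\mathbb{C}^d$ with $d\ge2$, and we do not know whether $H^\infty(\mathbb{C}^d)$ satisfies (\ref{GT}).

\item[(ii)] Theorem \ref{projective} concerns only $M=E=\mathbb{C}$. To obtain Lemma \ref{cover} for a general analytic crossed product, one would have to remove the term $\phi_2(xx^*)$ from (\ref{module}). We leave open whether this is always possible.
\end{enumerate}
\end{conclremarks}

\end{document}
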